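\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\bD{\mathbf D}
\def\cC{\mathcal C}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\cV{\mathcal V}
\def\fg{\mathfrak g}
\def\sH{\mathsf H}
\def\sL{\mathsf L}
\def\eps{\varepsilon}
\def\DO{{\rm DO}}
\def\WF{{\rm WF}}
\def\ad{{\rm ad}}
\def\Exp{{\rm Exp}}
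\def\supp{{\rm supp}\,}

\begin{document}

\title{Propagation of singularities on filtered manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a theorem of propagation of singularities for the group $e^{-itR^{1/m}}$, where $R$ is any non-negative Rockland differential operator of order $m$ on a vector bundle over a closed filtered manifold. A singularity is located by a cotangent direction together with the values of Casimir operators. It moves along a Lipschitz curve whose velocity is computed from the eigenvectors of the operator-valued symbol of $R$. No assumption is made on the step, on the osculating groups or on the multiplicities. The resulting light cone is optimal on every graded group, and it can be arbitrarily larger than the cone of the classical bicharacteristics. For subLaplacians, we obtain an exact propagation law in the generic representations on every Engel manifold. We also show that, for a generic distribution of rank at least three, the propagator converts $r$ adapted derivatives into almost $r/2$ classical ones off the diagonal, whatever the step.
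\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{From hypoellipticity to propagation}

Classical microlocal analysis starts from two theorems: elliptic regularity, and the propagation of singularities along bicharacteristics \cite{DuH}. On a filtered manifold, the first has a complete counterpart. The principal symbol is a field of operators over the unitary duals of the osculating groups, and ellipticity becomes the Rockland condition \cite{HN,vEY,DH1}. This theory has been extended to singular filtrations \cite{AMY} and microlocalised \cite{Moh}. A symbolic calculus on the noncommutative cotangent bundle was constructed by Fermanian-Kammerer, Fischer and Flynn \cite{FFF}, who name the propagation of singularities among its intended applications.

\smallskip

Much less is known about the second theorem. The main general result is due to Melrose \cite{Mel86}, with a full proof by Letrouit \cite{Let}. It concerns real scalar operators of order two and rests on the Fefferman--Phong inequality. For a subLaplacian, it says that singularities follow either normal geodesics, or abnormal extremals at some speed between $0$ and $1$. It does not say which speed a given singularity has. Finer results exist for particular geometries: symplectic characteristic cones \cite{LL,Mel84}, quasi-contact manifolds of dimension four \cite{Sav}, and the flat Martinet structure \cite{CdVL}. Semiclassical measures have been propagated on groups of Heisenberg type \cite{FF} and on the Engel group \cite{Ben}. In the last three works, the speeds appear as derivatives of the eigenvalues of an operator-valued symbol.

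\smallskip

In this article, we show that this is a general law. It holds on every closed filtered manifold, for systems of any order, and across all the strata of the unitary dual. To our knowledge, no general propagation theorem was available for Rockland operators of order greater than two, such as the Rumin--Seshadri Laplacians (see \cite{DH2}). For operators of higher order, the speeds cannot be bounded in terms of the classical principal symbol, see Example~\ref{ex:fast}.

\subsection{Main results}

\subsubsection{Setting}
Let $M$ be a closed manifold with a smooth measure and a filtration by sub-bundles $\{0\}=H^0\subseteq H^1\subseteq\dots\subseteq H^s=TM$ such that $[\Gamma(H^i),\Gamma(H^j)]\subset\Gamma(H^{i+j})$. We denote by $\fg_x=\oplus_j\fg_{x,j}$, $\fg_{x,j}=H^j_x/H^{j-1}_x$, the osculating Lie algebra and by $G_x$ its group. Let $E$ be a Hermitian bundle, and let $\DO^{\leq d}$ be the space of differential operators on $E$ of order at most $d$, the sections of $H^j$ having order $j$. An operator $D\in\DO^{\leq d}$ has a principal symbol $D_x\in\mathscr U(\fg_x)\otimes{\rm End}(E_x)$. For a unitary representation $\pi$ of $G_x$, the operator $\pi(D_x)$ acts on the smooth vectors $\cH_\pi^\infty\otimes E_x$.

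Throughout the paper, $R\in\DO^{\leq m}$ is formally self-adjoint and non-negative, $m>0$ is even, and $R$ is \emph{Rockland}: $\pi(R_x)$ is injective for every $x$ and every non-trivial $\pi\in\widehat G_x$. We study
$$
U(t)=e^{-itR^{1/m}}.
$$

\subsubsection{Modes and rays}
A \emph{mode} at $x$ is a pair $(\pi,w)$, where $\pi\in\widehat G_x$ and $w\in\cH_\pi^\infty\otimes E_x$ is a unit vector with $\pi(R_x)w=w$. For $\omega\in(H^1_x)^*$, let $\pi^\omega$ be the product of $\pi$ with the character whose differential is $i\omega$ on $\fg_{x,1}$ and $0$ on the other layers. The \emph{group velocity} $v\in H^1_x$ of the mode is defined by
\begin{equation}\label{eq:groupvel}
\omega(v)=\frac1m\,\frac{d}{d\tau}\Big|_{\tau=0}\langle\pi^{\tau\omega}(R_x)w,w\rangle .
\end{equation}

A \emph{Casimir operator} of order $d\geq1$ is a formally self-adjoint $K\in\DO^{\leq d}$ such that $K_x$ lies in the centre of $\mathscr U(\fg_x)\otimes{\rm End}(E_x)$ for every $x$. Then $\pi(K_x)$ is a real number for $\pi\in\widehat G_x$. Moreover $i[R,K]\in\DO^{\leq m+d-1}$, and we denote its principal symbol by $\{R,K\}_x$. A locally defined Casimir operator becomes a global one after cutting off and symmetrising. We fix any finite, possibly empty, family $K=(K_1,\dots,K_k)$ of Casimir operators of orders $d_1,\dots,d_k$, and we set
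$$
Z=S^*M\times\bR^k .
$$

Let $\Sigma_j\subset S^*M$ be the annihilator of $H^j$. A section $X$ of $H^1$ induces a vector field on $S^*M$, the projection of the Hamiltonian field of $\xi(X)$. At $\rho=(x,[\xi])\in\Sigma_1$ its value depends only on $X(x)$, and we call it the \emph{lift} of $X(x)$. An \emph{abnormal extremal} is a Lipschitz curve in $\Sigma_1$ whose derivative is almost everywhere such a lift.

\begin{definition}\label{def:ray}
Let $z=(\rho,\kappa)\in Z$ with $\rho=(x,[\xi])$, and let $j$ be the least integer such that $\xi|_{H^j}\neq0$.
\begin{enumerate}
\item A mode $(\pi,w)$ at $x$ \emph{lies over} $z$ when $\pi(K_{l,x})=\kappa_l$ for all $l$ and, for some $c\geq0$,
\begin{equation}\label{eq:directed}
\pi(Y)=ic\,\xi(Y)\ \text{ for } Y\in\fg_{x,j},\qquad \pi(Y)=0\ \text{ for }Y\in\fg_{x,i},\ i>j .
\end{equation}
\item Its \emph{velocity} $(\dot\rho,\dot\kappa)\in T_zZ$ is defined as follows. We set
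$$
\dot\kappa_l=\tfrac1m\langle\pi(\{R,K_l\}_x)w,w\rangle .
$$
If $j\geq2$, then $\dot\rho$ is the lift of the group velocity. If $j=1$, then $\pi$ is a character and $\pi(R_x)=r(x,c\xi)$, where $r$ is the classical principal symbol of $R$. In this case $\dot\rho$ is the projection to $S^*M$ of $\frac1m\langle\mathsf X_r(x,c\xi)w,w\rangle$, with $\mathsf X_r$ the Hamiltonian field of $r$ in any unitary trivialisation of $E$.
\item We denote by $V(z)\subset T_zZ$ the convex hull of the velocities of the modes over $z$. A \emph{ray} is a Lipschitz curve $\gamma:\bR\to Z$ with $\dot\gamma(t)\in V(\gamma(t))$ almost everywhere.
\end{enumerate}
\end{definition}

In all cases, $\dot\rho$ projects on $M$ to the group velocity.

\subsubsection{Statements}
In Section~\ref{sec:WF} we attach to a distribution $u$ a set $\WF_K(u)\subset Z$. Informally, $(\rho,\kappa)\in\WF_K(u)$ when $u$ has a singularity in the direction $\rho$ on which $K_l\approx\kappa_lR^{d_l/m}$. Our main result is the following.

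\begin{theorem}\label{thm:main}
For every distributional section $u$ of $E$, the set $\WF_K(u)$ is compact, and its projection to $S^*M$ is H\"ormander's wave front set $\WF(u)$. For every $z\in\WF_K(u)$, there is a ray $\gamma$ such that
$$
\gamma(0)=z\qquad\text{and}\qquad\gamma(t)\in\WF_K(U(t)u)\quad\text{for all }t\in\bR .
$$
\end{theorem}

Where the Casimir operators determine the representation and the eigenvalue is simple, $V(z)$ is a single vector. The theorem then prescribes the velocity of the singularity. It remains valid at eigenvalue crossings, at singular representations, and where the osculating group changes type.

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item Suppose that $r$ is scalar. Then each point of $\WF(u)$ propagates either along a bicharacteristic of $r^{1/m}$ in $S^*M\setminus\Sigma_1$, or along an abnormal extremal.
\item Let $R$ be a subLaplacian on a closed Engel manifold. For a suitable family $K$, the points of $Z$ carrying a mode which is non-trivial on $\fg_{x,3}$ form disjoint submanifolds $Z_1,Z_2,\dots$, one for each eigenvalue $\lambda_n(\beta,\mu)$ of $-\partial_y^2+(\beta y^2/2+\mu)^2$. Each $Z_n$ has a smooth flow $\Phi_t$, independent of $u$, such that
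$$
\WF_K(U(t)u)\cap Z_n=\Phi_t\big(\WF_K(u)\cap Z_n\big).
$$
Its orbits project to the characteristic curves, run at the velocity $\partial_\mu\sqrt{\lambda_n}$.
\end{enumerate}
\end{corollary}

For a subLaplacian, \eqref{eq:groupvel} gives $|v|\leq1$, so Part (1) contains the equiregular case of Melrose's theorem. Part (2) extends to all Engel manifolds the phenomenon found on flat models in \cite{CdVL,Ben}.

The next theorem shows that the velocities of Definition~\ref{def:ray} do occur. Let $S_t(x)$ be the set of $y\in M$ such that $(y,x)$ lies in the singular support of the Schwartz kernel of $U(t)$.

\begin{theorem}\label{thm:sharp}
Every point of $S_t(x)$ is joined to $x$, in time $t$, by the projection of a ray. Conversely:
\begin{enumerate}
\item Suppose that there is a mode at $x$ with $\pi(K_x)=\kappa$, and that all such modes have the same group velocity $v$. Then there is a Lipschitz curve $x(t)$ with $x(0)=x$, $\dot x(0)=v$ and $x(t)\in S_t(x)$ for all $t$.
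\item Suppose that a neighbourhood of $x$ is identified with a neighbourhood of the identity in a graded group $G$, with Haar measure and trivial bundle, and that $R$ is left-invariant and homogeneous there. Let $p:G\to\fg_1$ be the projection to the first layer, and let $V_G$ be the closed convex hull of the group velocities of all modes. Then, for small $t>0$,
$$
{\rm conv}\ p(S_t(x))=t\,V_G .
$$
Moreover, $\Exp(tv)\in S_t(x)$ whenever $v$ is the group velocity of a mode whose eigenvalue is simple.
\end{enumerate}
\end{theorem}

\begin{ex}\label{ex:fast}
Let $M$ be the product of a Heisenberg $3$-manifold, with frame $X,Y,T=[X,Y]$, and of a circle with unit field $W$. Set $L=-(X^2+Y^2+W^2)$ and
$$
R_a=L^2+aT^2,\qquad 0<a<1 .
$$
When $\pi(T)=i\lambda\neq0$ and $\pi(W)=i\eta$, the operator $\pi(R_a)$ has the simple eigenvalues $(\nu|\lambda|+\eta^2)^2-a\lambda^2$, $\nu=1,3,\dots$. Thus $R_a$ is Rockland, and it is non-negative because $L$ commutes with $T$ and $L\geq|T|$. It differs from $L^2$ by a term whose classical order is lower by two, so its bicharacteristics have speed $1$. However, for $\nu=\lambda=1$ and $\eta^2=1-a$,
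$$
\partial_\eta\big((1+\eta^2)^2-a\big)^{1/4}\geq\big(64(1-a)\big)^{-1/4}.
$$
By Theorem~\ref{thm:sharp}\,(2), singularities travel along the circle at least at this speed, which tends to infinity as $a\to1$.
\end{ex}

Our last result is quantitative. Let $W^r$ be the Sobolev spaces adapted to the filtration and $\sH^a$ the classical ones. For $r>0$, the optimal embedding is $W^r\subset\sH^{r/s}$. The part of a wave which actually travels is usually more regular.

\begin{theorem}\label{thm:gain}
Let $j\geq1$ and $\varphi,\psi\in C^\infty(M)$. Suppose that no abnormal extremal contained in $\Sigma_j$ joins a point over $\supp\varphi$ to a point over $\supp\psi$. Then, for every $t\in\bR$,
$$
\psi\,U(t)\,\varphi:W^r\longrightarrow\sH^{a}\quad\text{is bounded whenever } 0\leq a<r/j .
$$
\end{theorem}

For an open dense set of distributions of rank at least three, no non-constant curve has an abnormal lift in $\Sigma_2$, where $H^2=H^1+[H^1,H^1]$ (see \cite{CJT}). If the filtration is generated by such a distribution, Theorem~\ref{thm:gain} applies with $j=2$ to all $\varphi,\psi$ with disjoint supports, whatever the step.

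\begin{remark}
Where $V(z)$ is not a single vector, Theorem~\ref{thm:main} does not decide which rays carry the singularities of a given solution. Melrose's theorem also covers non-equiregular structures, which are not treated here. We do not address quantum ergodicity, the other main motivation of \cite{FFF}.
\end{remark}

\subsection{Ingredients of the proofs}

Commutators in the filtered calculus gain nothing in general. We therefore work with the observables for which they do gain: scalar classical pseudodifferential operators and Casimir operators. The combination of classical and filtered operators, as well as the cone \eqref{eq:directed}, goes back to Helffer and Nourrigat \cite{HN}; see also \cite{Moh}. Casimir operators are unbounded and not elliptic, and the first step is to take functions of them modulo $O(h^\infty)$.

\smallskip

The second step replaces the Fefferman--Phong inequality. A sequence of quasimodes which concentrates at a point of $Z$ generates a unitary representation of the osculating group, and its mean velocity is an average of velocities of modes. By compactness, this gives an inequality of Mourre type \cite{Mou} in a narrow window of energies. No spectral gap or diagonalisation is involved.

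\smallskip

The inequality is iterated with monotone cut-offs, in the manner of \cite{HSS}, and the rays are obtained as limits of polygons, as in viability theory \cite{AC}. For symmetric hyperbolic systems, propagation along convex sets of group velocities is due to Ivrii \cite{Iv}.

\subsection{Organisation of the paper}
Section~\ref{sec:slow} sets up the observables and their calculus, and Section~\ref{sec:WF} defines the wave front set. Velocities are computed in Section~\ref{sec:vel}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:prop}, Theorem~\ref{thm:sharp} and Corollary~\ref{cor:main} in Section~\ref{sec:sharp}, and Theorem~\ref{thm:gain} in Section~\ref{sec:gain}.

\section{Slow observables}\label{sec:slow}

In this section, we introduce an algebra of operators which commute with everything to leading order. We construct its functional calculus and describe its limits at high frequency.

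\subsection{Mixed operators}

We use the following facts from \cite{DH1,DH2}. The operator $R$ is essentially self-adjoint, with compact resolvent and smooth eigenfunctions. Adding to $R$ the projection on its kernel changes $U(t)$ by a smoothing operator; we do so and keep the notation $R$. The powers $R^{r/m}$ have order $r$ in the filtered calculus, so that $\|R^{r/m}u\|$ is a norm on $W^r$. We have $\cap_rW^r=C^\infty$ and $\cup_rW^r=\mathcal D'$, and $\DO^{\leq d}$ maps $W^{r+d}$ to $W^r$ for all real $r$. Norms without index are $L^2$-norms.

\begin{notation}
Let $\sL^d$ be the space of classical pseudodifferential operators of order $d$ on $E$, in H\"ormander's sense. Such an operator is \emph{scalar} when its principal symbol is. For $d\in\bZ$, we set
$$
\cM^d={\rm span}\ \sL^0\cdot\DO^{\leq d}\quad(d\geq0),\qquad\cM^d=\sL^d\quad(d<0).
$$
\end{notation}

\begin{lemma}\label{lem:mixed}
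We have $\cM^d\cM^e\subset\cM^{d+e}$, and $\cM^d$ maps $W^{r+d}$ to $W^r$ for all $r\in\bR$. If $S$ is a Casimir operator of order $d$, or a scalar element of $\sL^0$ and $d=0$, then
\begin{equation}\label{eq:central}
[S,\cM^e]\subset\cM^{d+e-1}.
\end{equation}
\end{lemma}

\begin{proof}
Fix a connection on $E$. For a vector field $X$, we have $[\nabla_X,\sL^d]\subset\sL^d$ and $\sL^d\nabla_X\subset\sL^{d+1}$. Since every vector field has order at least one, the product rule follows.

If $Q\in\sL^0$, then $R^NQ\in\cM^{Nm}$ maps $W^{Nm}$ to $L^2$. Hence $Q$ is bounded on $W^{Nm}$, and on every $W^r$ by duality and interpolation. This gives the mapping property for $d\geq0$. For $d<0$, write $T=R^{-N}(R^NT)$ with $N$ large.

By the Leibniz rule, it suffices to check \eqref{eq:central} on the operators $\nabla_X$ and on $\sL^e$, $e\leq0$. This is clear when $S\in\sL^0$. If $S$ is a Casimir operator, the case of $\nabla_X$ follows from the definition. Modulo $\DO^{\leq d-1}$, $S$ is a sum of products of scalar functions and operators $\nabla_X$. The commutator of each such factor with $\sL^e$ gains at least one order.
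\end{proof}

\subsection{The semiclassical algebras}

From now on, operators and sections depend on $h\in(0,1]$. We set
$$
P=h^mR,\qquad\|u\|_r=\|(P+P^{-1})^ru\|,\quad r\in\bR .
$$
Let $\cO$ be the algebra of families $T$ of operators on $C^\infty(M;E)$ such that, for every $r$, there are $r'$ and $C$ with $\|Tu\|_r\leq C\|u\|_{r'}$ for all $h$. We write $h^\infty\cO=\cap_Nh^N\cO$. By Lemma~\ref{lem:mixed},
\begin{equation}\label{eq:scale}
\|P^{a}h^dTu\|\lesssim\|P^{a+d/m}u\|,\qquad T\in\cM^d,\ a\in\bR .
\end{equation}
Hence $h^d\cM^d\subset\cO$, and smoothing operators belong to $h^\infty\cO$.

\begin{definition}
The algebra $\cS$ of \emph{slow observables} is generated by the scalar elements of $\sL^0$ and the operators $h^{d_l}K_l$. A \emph{symbol} of $B\in\cS$ is a function $b$ on $Z$ obtained from an expression of $B$ by replacing these generators with their principal symbols and with $\kappa_l$, respectively. We denote by $\cT$ the set of $T\in\cO$ such that
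$$
\ad_{B_1}\cdots\ad_{B_n}T\in h^n\cO\qquad\text{for all } n \text{ and all } B_1,\dots,B_n\in\cS .
$$
\end{definition}

Every real function on $Z$ which is smooth in $\rho$ and polynomial in $\kappa$ is a symbol of a symmetric $B\in\cS$. Symbols of symmetric operators are always taken real.

The set $\cT$ is an algebra, it contains $h^\infty\cO$, and $[\cS,\cT]\subset h\cT$. By \eqref{eq:central}, it contains every $h^d\cM^d$. It also contains $f(P)$ for $f\in C_c^\infty(0,\infty)$. Indeed, $(P-\zeta)^{-1}$ has norm at most $|{\rm Im}\,\zeta|^{-1}$ for each $\|\cdot\|_r$, and
$$
[B,(P-\zeta)^{-1}]=-(P-\zeta)^{-1}[B,P](P-\zeta)^{-1}.
$$
So the resolvent lies in $\cT$ with bounds polynomial in $|{\rm Im}\,\zeta|^{-1}$, and the Helffer--Sj\"ostrand formula \cite{DS} applies.

\subsection{Functions of slow observables}

Let $B\in\cS$ be symmetric, with $B\in\sum_{0\leq e\leq d}h^e\cM^e$. We do not know that $B$ is essentially self-adjoint, so we truncate it. For $0<\delta\leq1/(2d+2)$, set
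$$
\Pi=1_{[h^\delta,h^{-\delta}]}(P),\qquad\tilde B=\Pi B\Pi .
$$
The operator $\tilde B$ is self-adjoint of finite rank. Since $1-\Pi\in h^\infty\cO$, we have $\tilde B-B\in h^\infty\cO$.

\begin{notation}
Let $\cC$ be the space of real smooth functions $\theta$ on $\bR$ with $\theta'\in C_c^\infty(\bR)$, and let $\cC_+$ consist of those supported in $(0,\infty)$. For $\theta\in\cC$, we write $\theta(B)$ for $\theta(\tilde B)$.
\end{notation}

\begin{proposition}\label{prop:calc}
Let $\theta,\theta^\flat\in\cC$ and $T\in\cT$.
\begin{enumerate}
\item We have $\theta(B)\in\cT$ and $[\theta(B),T]\in h\cT$. Modulo $h^\infty\cO$, the operator $\theta(B)$ does not depend on $\delta$.
\item If $B$ is a polynomial in $t$ and $\bD=\partial_t+\frac ih[T,\cdot\,]$, then $\bD\theta(B)-\theta'(B)\,\bD B\in h\cT$.
\item For $S=\theta(B)$ or $S=B$, and for every $N$, we have $S^NT\in\cT S+h^N\cT$.
\item If $\theta$ and $\theta^\flat$ have disjoint supports, then $\theta(B)\,T\,\theta^\flat(B)\in h^\infty\cO$.
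\end{enumerate}
All bounds are locally uniform in $t$.
\end{proposition}

\begin{proof}
For $r\in\bZ$, the operator $P^rBP^{-r}-B$ is a finite sum of terms $\pm P^a[P,B]P^{-a-1}$. By \eqref{eq:central} and \eqref{eq:scale},
$$
\|P^r\tilde BP^{-r}-\tilde B\|\leq C_rh^{1-\delta(d+1)}\leq C_rh^{1/2}.
$$
Thus $\|P^re^{i\sigma\tilde B}P^{-r}\|\leq e^{C_r}$ for $|\sigma|\leq h^{-1/2}$. This norm is always at most $h^{-2\delta|r|}$, hence at most $|\sigma|^{4\delta|r|}$ for $|\sigma|\geq h^{-1/2}$. Therefore $e^{i\sigma\tilde B}\in\cO$, with bounds polynomial in $\sigma$.

If $\mathfrak d$ is a commutator or $\partial_t$, Duhamel's formula reads
\begin{equation}\label{eq:duhamel}
\mathfrak d\,e^{i\sigma\tilde B}=i\sigma\int_0^1e^{i\tau\sigma\tilde B}\,(\mathfrak d\tilde B)\,e^{i(1-\tau)\sigma\tilde B}\,d\tau .
\end{equation}
By induction on the number of commutators, $e^{i\sigma\tilde B}\in\cT$. Then \eqref{eq:duhamel} gives $[T,e^{i\sigma\tilde B}]\in h\cT$, and next $\bD e^{i\sigma\tilde B}-i\sigma e^{i\sigma\tilde B}\bD B\in h\sigma\cT$. Similarly, two values of $\delta$ give the same group modulo $h^\infty\cO$. All these bounds are polynomial in $\sigma$. Writing $\theta'(\lambda)=\int\vartheta(\sigma)e^{i\sigma\lambda}d\sigma$ with $\vartheta$ Schwartz, we have
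$$
\theta(\tilde B)=\theta(0)+\int\vartheta(\sigma)\,\frac{e^{i\sigma\tilde B}-1}{i\sigma}\,d\sigma,
\qquad \frac{e^{i\sigma\tilde B}-1}{i\sigma}=\tilde B\int_0^1e^{i\tau\sigma\tilde B}d\tau .
$$
Parts (1) and (2) follow. Part (3) comes from $S^NT=\sum_n\binom Nn(\ad_S^nT)S^{N-n}$. For Part (4), take $\theta_1\in\cC$ with $\theta\theta_1=\theta$ and $\theta_1\theta^\flat=0$, write $\theta(B)=\theta(B)\theta_1(B)^N$, and apply Part (3).
\end{proof}

\subsection{Limits at high frequency}\label{subsec:limits}

Fix a sequence $h_n\to0$ and a free ultrafilter on $\mathbb N$, along which limits are taken. The bounded sequences of $L^2(M;E)$, modulo those tending to zero, form a Hilbert space. Let $\cK^\infty$ be the subspace of classes having a representative bounded in every norm $\|\cdot\|_r$. By interpolation, such a representative tends to zero in every norm as soon as it does in $L^2$. Hence $\cO$ acts on $\cK^\infty$, the ideal $h\cO$ acts by zero, and $\cS$ commutes with $\cT$ on $\cK^\infty$.

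For a compact interval $I\subset(0,\infty)$, let $\cK_I$ be the set of classes $u$ with $f(P)u=u$ for all $f\in C_c^\infty(0,\infty)$ equal to $1$ near $I$. It is a closed subspace contained in $\cK^\infty$, and every element of $\cO$ is bounded on it. We write $\cK_1$ for $\cK_{\{1\}}$; on this space $P=1$.

\begin{lemma}\label{lem:measure}
There is a compact set $Z^c=S^*M\times[-C,C]^k$, independent of $(h_n)$, with the following property. For $I\subset[1/2,2]$, the space $\cK_I$ carries a projection-valued measure on $Z^c$ for which $B\in\cS$ acts as $b$, and $\theta(B)$ acts as $\theta(b)$.
\end{lemma}

\begin{proof}
The algebra $\cS$ preserves $\cK_I$ and acts on it as a commutative $*$-algebra of bounded operators. Since $\sL^{-1}\subset h\cO$, the scalar elements of $\sL^0$ define a representation of $C(S^*M)$. The spectral theorem gives the measure. Finally, $e^{i\sigma\tilde B}$ acts on $\cK_I$ as the unitary group generated by $b$.
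\end{proof}

The associated scalar measure of $u\in\cK_I$ is called its \emph{defect measure}.

\section{The wave front set}\label{sec:WF}

We now define $\WF_K$ and compare it with H\"ormander's wave front set. It is convenient to allow $u$ to depend on $h$.

\subsection{Definition and localisation}

A family $u=(u_h)$ is \emph{tempered} when $\|R^{-N}u_h\|\lesssim h^{-N}$ for some $N$. A fixed distribution is an example. An \emph{energy cut-off} is a non-negative $\chi\in C_c^\infty(1/2,2)$ equal to $1$ near $1$. For $u$ tempered, there is $N_0$ such that $\|\chi(P)u\|_r\lesssim h^{-N_0}$ for all $r$. By interpolation, if $T\in\cO$ and $T\chi(P)u=O(h^\infty)$ in $L^2$, the same holds in every norm $\|\cdot\|_r$.

\begin{definition}\label{def:WF}
Let $u$ be tempered. A point $z\in Z$ is not in $\WF_K(u)$ when there are a symmetric $B\in\cS$ with symbol $b$, a function $\theta\in\cC$ and an energy cut-off $\chi$ such that
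$$
\theta(b(z))\neq0\qquad\text{and}\qquad\theta(B)\chi(P)u=O(h^\infty).
$$
\end{definition}

The set $\WF_K(u)$ is closed. It depends on $R$ through the energy cut-off.

\begin{proposition}\label{prop:loc}
We have $\WF_K(u)\subset Z^c$. Let $B\in\cS$ be symmetric, with $b<0$ on $\WF_K(u)$. Then, for every energy cut-off $\chi$ supported close enough to $1$,
$$
\theta(B)\chi(P)u=O(h^\infty)\qquad\text{for all }\theta\in\cC_+ .
$$
\end{proposition}

\begin{proof}
We prove the estimate assuming only that $b<0$ on $\WF_K(u)\cap Z^c$. The inclusion then follows by taking $b$ negative on $Z^c$ and positive at a given point outside $Z^c$.

Cover the compact set $Z^c\cap\{b\geq0\}$ by finitely many sets $\{\theta_i(b_i)\neq0\}$ such that $\theta_i(B_i)\chi_i(P)u=O(h^\infty)$. Let $\chi$ be supported where all the $\chi_i$ equal $1$, and let $\tilde\chi$ be an energy cut-off equal to $1$ on $\supp\chi$. Set $y=\chi(P)u$. We claim that, for $\theta\in\cC_+$,
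\begin{equation}\label{eq:claim}
y':=\tilde\chi(P)\theta(B)y=O(h^\infty).
\end{equation}
Otherwise $\|y'\|\geq h^{N_1}$ for some $N_1$ along a sequence $h_n\to0$, and $y'/\|y'\|$ defines a unit vector of $\cK_{[1/2,2]}$. By Proposition~\ref{prop:calc}\,(4), its defect measure is supported in $\{b\geq0\}$. On the other hand, $y'=T\chi_i(P)u$ with $T\in\cT$, so Proposition~\ref{prop:calc}\,(3) gives $\theta_i(B_i)^Ny'=O(h^{N-N_0})$ for all $N$. The defect measure therefore vanishes on each set $\{\theta_i(b_i)\neq0\}$. This contradiction proves \eqref{eq:claim}.

Let $\tilde\theta\in\cC_+$ be equal to $1$ near $\supp\theta$. By \eqref{eq:claim} and Proposition~\ref{prop:calc}\,(4),
$$
\theta(B)y=[\theta(B),\tilde\chi(P)]\,\tilde\theta(B)y+O(h^\infty).
$$
The commutator lies in $h\cO$, and we conclude by iteration.
\end{proof}

\subsection{Link with H\"ormander's wave front set}

Let $\WF_0(u)$ denote the projection of $\WF_K(u)$ to $S^*M$.

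\begin{proposition}\label{prop:proj}
Let $u$ be tempered, $\rho\in S^*M$ and $Q\in\sL^0$.
\begin{enumerate}
\item If the microsupport of $Q$ does not meet $\WF_0(u)$, then $Q\chi(P)u=O(h^\infty)$ for some energy cut-off $\chi$.
\item If $Q$ is scalar and elliptic at $\rho$, and $Q\chi(P)u=O(h^\infty)$, then $\rho\notin\WF_0(u)$.
\item If $Q$ is the identity microlocally near $\rho$, and $\chi(P)Qu=O(h^\infty)$, then $\rho\notin\WF_0(u)$.
\item If $u$ does not depend on $h$, then $\WF_0(u)=\WF(u)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take a symmetric scalar $B\in\sL^0$ with $b<0$ on $\WF_0(u)$ and $Q(B-1)$ smoothing. Take $\theta\in\cC_+$ with $\theta(1)=1$. On $[-\|B\|,\|B\|]$ we may write $1-\theta(\lambda)=(\lambda-1)\theta_1(\lambda)$ with $\theta_1\in\cC$. Hence $Q(1-\theta(B))\in h^\infty\cO$, and Proposition~\ref{prop:loc} applies.

(2) Take $B=Q^*Q$ and $\theta(\lambda)=\lambda\theta_1(\lambda)$ with a suitable $\theta_1\in C_c^\infty(\bR)$.

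(3) Take a symmetric scalar $B\in\sL^0$ with $b(\rho)=1$ and $B(1-Q)$ smoothing, and $\theta\in C_c^\infty(0,\infty)$ with $\theta(1)=1$. Since $\theta$ is divisible by every power of $\lambda$, Proposition~\ref{prop:calc}\,(3) shows that
$$
T=\theta(B)\chi(P)(1-Q)\in h^\infty\cO .
$$
Moreover, $T$ is uniformly bounded from $\|\cdot\|_{-r}$ to $L^2$ for every $r$. By interpolation, it is $O(h^\infty)$ from $\|\cdot\|_{-r}$ to $L^2$ for every $r$. Thus $Tu=O(h^\infty)$, and $\theta(B)\chi(P)u=O(h^\infty)$.

(4) If $Qu$ is smooth, then $\chi(P)Qu=O(h^\infty)$, so Part (3) gives $\WF_0(u)\subset\WF(u)$. The converse follows from Part (1) and the identity
\begin{equation}\label{eq:LP}
u=c_\chi\int_0^1\chi(h^mR)u\,\frac{dh}h\quad\text{modulo } C^\infty,
\end{equation}
where $c_\chi>0$ is a constant.
\end{proof}

\section{Velocities of wave packets}\label{sec:vel}

In this section, we define velocities in terms of quasimodes and compute them in the representations of the osculating groups.

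\subsection{Packets}

\begin{definition}
A \emph{packet} at $z\in Z$ is a unit vector $u\in\cK_1$, for some sequence $h_n\to0$, whose defect measure is $\delta_z$.
\end{definition}

For a packet $u$, set $\ell(B)=\frac1m\langle\frac ih[P,B]u,u\rangle$. We have $\ell(BB')=b(z)\ell(B')+b'(z)\ell(B)$, and $\ell(B)$ is real for symmetric $B$. Moreover, $\ell$ vanishes on $\sL^{-1}$, because $h^{-1}\sL^{-1}\subset\cO$ and $Pu=u$. Hence $\ell(B)=db(\mathsf v)$ for a unique $\mathsf v\in T_zZ$, called the \emph{velocity} of the packet.

In the same way, $f\mapsto\langle\frac ih[f(P),B]u,u\rangle$ is a derivation at the point $1$ of the algebra generated by the polynomials and $C_c^\infty(0,\infty)$. It is thus a multiple of $f'(1)$. We fix a real $f\in C_c^\infty(0,\infty)$ equal to $\lambda^{1/m}$ on $[1/2,2]$, and we set $F=f(P)$. Then
\begin{equation}\label{eq:F}
\big\langle\tfrac ih[F,B]u,u\big\rangle=db(\mathsf v).
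\end{equation}

\begin{notation}
We denote by $V_0(z)$ the convex hull of the velocities of the packets at $z$.
\end{notation}

\begin{remark}\label{rem:diag}
Let $u^\nu\in\cK_1$ be unit vectors, possibly for different sequences $(h_n)$, whose defect measures tend to $\delta_z$. Suppose that $\langle Tu^\nu,u^\nu\rangle$ converges for finitely many given $T\in\cO$. Then some packet $u$ at $z$ has these limits as its values $\langle Tu,u\rangle$. Indeed, $u^\nu$ has a representative with spectrum in $[1-1/\nu,1+1/\nu]$, and concentration at $z$ is tested by finitely many slow observables. It suffices to select one suitable term from each representative.

Consequently, the graph of $V_0$ is a compact subset of $TZ$.
\end{remark}

\subsection{The representation generated by a packet}

\begin{proposition}\label{prop:vel}
For every $z\in Z$, we have $V_0(z)\subset V(z)$.
\end{proposition}

Let $u$ be a packet at $z=(\rho,\kappa)$, with $\rho=(x,[\xi])$ and $j$ as in Definition~\ref{def:ray}. We repeat the construction of Section~\ref{subsec:limits} with functions instead of sections. Let $\cV$ be the space of classes $\phi$ of sequences $\phi_n\in C^\infty(M)$ such that:
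\begin{itemize}
\item[(a)] $h_n^dD\phi_n$ is bounded in $L^2$ for every differential operator $D$ of order at most $d$ for the filtration;
\item[(b)] $Q\phi=q(\rho)\phi$ for every classical operator $Q$ of order $0$, with principal symbol $q$.
\end{itemize}

\begin{lemma}\label{lem:rep}
There is a unitary representation $\pi$ of $G_x$ on the closure of $\cV$ such that $\cV$ consists of smooth vectors and, for $X\in\Gamma(H^i)$, the operator $h^iX$ acts on $\cV$ as $\pi(X(x)\ {\rm mod}\ H^{i-1}_x)$. It satisfies \eqref{eq:directed}, with $c$ a non-negative self-adjoint operator.
\end{lemma}

\begin{proof}
The operator $h^iX$ preserves (a), and it preserves (b) because $[Q,h^iX]=O(h)$. By integration by parts, it is well defined and skew-symmetric on $\cV$. If $X(x)\in H^{i-1}_x$, then $X$ is a sum of a section of $H^{i-1}$ and of sections of $H^i$ multiplied by functions vanishing at $x$. In this case $h^iX$ acts by zero. We obtain a representation of $\fg_x$ on $\cV$.

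Let us integrate it. Extend $Y\in\fg_x$, linearly in $Y$, to a field $Y_h=\sum_ih^iX_i$ with $X_i\in\Gamma(H^i)$. The $C^\infty(M)$-module $\sum_ih^i\Gamma(H^i)$ is closed under brackets, and it has finitely many generators whose structure functions are bounded in $C^\infty$ uniformly in $h$. The flow of $Y_h$ therefore transforms these generators by uniformly smooth matrices, and composition with the flow preserves (a). It commutes with $Q$ and preserves the $L^2$-norm up to $O(h)$. Hence the time-one flow defines an isometry $e^Y$ of $\cV$. By (a), the maps $Y\mapsto e^{Y_h}\phi_n$ are bounded in $C^\infty(\fg_x;L^2)$, so derivatives in $Y$ pass to the limit. On $\cV$ we obtain $e^{Y}Y'e^{-Y}=e^{\ad Y}Y'$ and, by Duhamel's formula,
$$
\frac d{d\tau}e^{Y(\tau)}=e^{Y(\tau)}\,\frac{1-e^{-\ad Y(\tau)}}{\ad Y(\tau)}\dot Y(\tau).
$$
If $\Exp\,Y(\tau)=\Exp\,Y_0\ \Exp\,\tau Y_1$, the right-hand side is $e^{Y(\tau)}Y_1$. Thus $e^{Y(\tau)}=e^{Y_0}e^{\tau Y_1}$, and $\pi(\Exp\,Y)=e^Y$ is a representation.

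Choose $X_0\in\Gamma(H^j)$ with $\xi(X_0)=1$, and $Q$ microsupported near $\rho$ with $q(\rho)=1$. For $X\in\Gamma(H^i)$, $i\geq j$, we may write $QX=Q'X_0+Q''$ with $Q',Q''$ of order $0$ and $q'(\rho)=\xi(X)$. Multiplying by $h^i$ gives \eqref{eq:directed} with $c=h^jX_0/i$. Finally, $Q^*(X_0/i)Q$ is non-negative modulo a bounded operator. So $c\geq0$ on $\cV$, which is a core since it is dense and invariant under $\pi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vel}]
Trivialise $E$ unitarily near $x$. The components of $u$, cut off near $x$, define a unit vector $w\in\cV\otimes E_x$. An operator $h^dD$ with $D\in\DO^{\leq d}$ acts on it as $\pi(D_x)$, and an element of $\sL^0$ acts on $\cV\otimes E_x$ through its principal symbol at $\rho$. Therefore
$$
\pi(R_x)w=w,\qquad\pi(K_{l,x})w=\kappa_lw,\qquad\ell(h^{d_l}K_l)=\tfrac1m\langle\pi(\{R,K_l\}_x)w,w\rangle .
$$
It remains to compute $m\,\ell(Q)=\langle h^{m-1}i[R,Q]u,u\rangle$ for a scalar $Q\in\sL^0$ with real symbol $q$.

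Suppose first that $j\geq2$. Write $R=\sum_\alpha a_\alpha X^\alpha$ in a frame $(X_l)$ adapted to the filtration, and expand $[R,Q]$ by the Leibniz rule. Only the monomials of order $m$ contribute. Consider a term $[a_\alpha,Q]X_lX^{\alpha'}$, where $X_l$ is the first factor of $X^\alpha$. The operator $[a_\alpha,Q]X_l$ lies in $\sL^0$, and its symbol is a multiple of $\xi(X_l)$. If $X_l$ has order one, this symbol vanishes at $\rho$. Otherwise, $X^{\alpha'}$ has order at most $m-2$. In both cases the term does not contribute. In each remaining term, one factor $X_l$ is replaced by $i[X_l,Q]\in\sL^0$. It contributes only if $X_l$ has order one, and then the new factor acts as $i\omega(X_l)$, where $\omega(X)$ is the derivative of $q$ along the lift of $X$. Hence
$$
m\,\ell(Q)=\frac d{d\tau}\Big|_{\tau=0}\langle\pi^{\tau\omega}(R_x)w,w\rangle .
$$

Suppose now that $j=1$. Microlocally near $\rho$, an element of $\sL^{m-1}$ is a polynomial of degree $m-1$ in $X_0$ with coefficients in $\sL^0$. So $h^{m-1}i[R,Q]$ acts as its classical principal symbol evaluated at $(x,c\xi)$. This symbol is $\mathsf X_rq$ plus a commutator with $r$. Since $r(x,c\xi)w=w$, we get $m\,\ell(Q)=\langle(\mathsf X_rq)(x,c\xi)w,w\rangle$.

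To conclude, we decompose the separable subrepresentation generated by the components of $w$ as a direct integral of irreducible representations $\pi_a$, and we write $w=\int^\oplus w_a\,d\mu(a)$. For almost every $a$, the vector $w_a$ is smooth and satisfies the same eigenvalue equations. The operator $c$ commutes with $\pi$ by \eqref{eq:directed}, so it acts in $\pi_a$ as a non-negative number. Thus $(\pi_a,w_a/\|w_a\|)$ is a mode over $z$ whenever $w_a\neq0$. The formulae above express the velocity of $u$ as the barycentre of the velocities of these modes for the probability measure $\|w_a\|^2d\mu(a)$. In finite dimension, such a barycentre belongs to their convex hull.
\end{proof}

\section{Propagation}\label{sec:prop}

This section is devoted to the following statement. Together with Propositions~\ref{prop:loc}, \ref{prop:proj} and~\ref{prop:vel}, it implies Theorem~\ref{thm:main}. We write $u(t)=U(t)u$.

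\begin{theorem}\label{thm:V0}
Let $u$ be tempered and $z_0\in\WF_K(u)$. There is a Lipschitz curve $\gamma:\bR\to Z$ with $\gamma(0)=z_0$, $\dot\gamma\in V_0(\gamma)$ almost everywhere, and $\gamma(t)\in\WF_K(u(t))$ for all $t$.
\end{theorem}

\subsection{Escape functions}

\begin{proposition}\label{prop:escape}
Let $g(t,\rho,\kappa)$ be real, smooth in $\rho$ and polynomial in $(t,\kappa)$. Suppose that
\begin{equation}\label{eq:escape}
\partial_tg+dg(\mathsf v)<0\qquad\text{whenever } t\in[t_0,t_1],\ g(t,z)\geq0,\ \mathsf v\in V_0(z).
\end{equation}
If $g(t_0,\cdot)<0$ on $\WF_K(u(t_0))$, then $g(t_1,\cdot)\leq0$ on $\WF_K(u(t_1))$. If the first inequality in \eqref{eq:escape} is reversed, the same holds with the roles of $t_0$ and $t_1$ exchanged.
\end{proposition}

Let $B=B(t)\in\cS$ be symmetric and polynomial in $t$, with symbol $g$. Set $\bD=\partial_t+\frac ih[F,\cdot\,]$. The proposition relies on the following inequality.

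\begin{lemma}\label{lem:mourre}
There are an energy cut-off $\tilde\chi$ and a function $\theta^\flat\in\cC$ supported in $(-\infty,0)$ such that, for small $h$ and all $t\in[t_0,t_1]$,
$$
\tilde\chi(P)\big(\bD B-\theta^\flat(B)\big)\tilde\chi(P)\leq0 .
$$
\end{lemma}

\begin{proof}
The graph of $V_0$ is compact, so \eqref{eq:escape} persists on $\{g\geq-\eps\}$ for some $\eps>0$. We can therefore choose $\theta^\flat\geq0$ such that
\begin{equation}\label{eq:neg}
\partial_tg+dg(\mathsf v)-\theta^\flat(g)<0\qquad\text{for all }t\in[t_0,t_1],\ z\in Z,\ \mathsf v\in V_0(z).
\end{equation}
Suppose that the inequality fails for arbitrarily narrow cut-offs $\tilde\chi$. We then obtain $h_n\to0$, $t_n\to t$, and a unit vector of $\cK_1$ on which the quadratic form of $\bD B(t)-\theta^\flat(B(t))$ is non-negative. Let $A$ be the bounded self-adjoint operator on $\cK_1$ associated with this form. It commutes with $\cS$, because $\cS$ commutes with $\cT$ on $\cK^\infty$. The joint spectrum of $A$ and $\cS$ thus contains a point $(\lambda,z)$ with $\lambda\geq0$. We apply Remark~\ref{rem:diag} to approximate joint eigenvectors. This produces a packet at $z$ whose velocity satisfies $\partial_tg+dg(\mathsf v)-\theta^\flat(g)=\lambda$, by \eqref{eq:F}. This contradicts \eqref{eq:neg}.
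\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:escape}]
Let $\chi$ be an energy cut-off with $\tilde\chi\chi=\chi$, narrow enough for Proposition~\ref{prop:loc} to apply to $u(t_0)$ and $B(t_0)$. The family $y(t)=\chi(P)u(t)$ solves $\partial_ty=-\frac ihFy$. Consider the statement
\begin{equation}\label{eq:ind}
\sup_{t_0\leq t\leq t_1}\|\theta(B(t))y(t)\|_r=O(h^\nu)\qquad\text{for all }\theta\in\cC_+\text{ and all }r.
\end{equation}
It holds for $\nu=-N_0$. We show that it holds for $\nu+1/2$ when it holds for $\nu$. By Definition~\ref{def:WF}, this will prove the proposition.

Let $\theta\in\cC_+$ satisfy $\theta'=\zeta^2$ with $\zeta\in C_c^\infty(0,\infty)$ real. Since $\zeta\theta^\flat=0$, Proposition~\ref{prop:calc}\,(1) and~(2) give
\begin{equation}\label{eq:comm}
\tilde\chi(P)\,\bD\theta(B)\,\tilde\chi(P)=\zeta(B)\tilde\chi(P)\big(\bD B-\theta^\flat(B)\big)\tilde\chi(P)\zeta(B)+hT,\qquad T\in\cT .
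\end{equation}
Choose $\theta_1,\theta_2\in\cC_+$ with $\theta_1=1$ near $\supp\theta$ and $\theta_2=1$ near $\supp\theta_1$. We have
$$
\bD\theta(B)=(\bD\theta(B))\,\theta_1(B)+\theta(B)\,\bD\theta_1(B).
$$
So $hT$ is a sum of products of elements of $\cT$, each containing a factor $\theta(B)$, $\theta_1(B)$ or $\zeta(B)$. By Proposition~\ref{prop:calc}\,(4), $T=\theta_2(B)T\theta_2(B)$ modulo $h^\infty\cO$. Lemma~\ref{lem:mourre}, \eqref{eq:comm} and \eqref{eq:ind} now yield
$$
\frac d{dt}\langle\theta(B)y,y\rangle\leq Ch\|\theta_2(B)y\|_r^2+O(h^\infty)\leq C'h^{2\nu+1}.
$$
At $t=t_0$, the quantity $\langle\theta(B)y,y\rangle$ is $O(h^\infty)$ by Proposition~\ref{prop:loc}. Being non-negative, it is $O(h^{2\nu+1})$ on $[t_0,t_1]$.

The square of any element of $\cC_+$ is bounded by such a function $\theta$. This proves \eqref{eq:ind} for $\nu+1/2$ and $r=0$. The other norms follow from
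$$
\theta(B)y=\theta(B)\tilde\chi(P)\theta_1(B)y+O(h^\infty).
$$
The reversed statement is obtained by integrating backwards in time.
\end{proof}

\subsection{Construction of the rays}

We embed $S^*M$, and hence $Z$, in a Euclidean space. Let $C_0$ bound the vectors of all the sets $V_0(z)$.

\begin{lemma}\label{lem:step}
Let $z_0\in\WF_K(u)$ and $0<\tau\leq1$. Then $V_0(z_0)\neq\emptyset$. If $C$ is the closed convex hull of the sets $V_0(z)$ with $|z-z_0|\leq(C_0+1)\tau$, then $\WF_K(u(\pm\tau))$ meets $z_0\pm\tau C$.
\end{lemma}

\begin{proof}
If $V_0(z_0)$ were empty, $V_0$ would be empty near $z_0$. For small $\eps>0$, the function $g=\eps(1+2t)-|z-z_0|^2$ would then satisfy \eqref{eq:escape} vacuously on $[-1,0]$. As $g(-1,\cdot)<0$ and $g(0,z_0)>0$, this is impossible.

We treat the sign $+$, the other being symmetric. For $t\geq0$, let $e(t,z)$ be the difference between $z-z_0$ and its nearest point in $tC$. The function $|e|^2$ is of class $C^1$, with
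$$
\nabla_z|e|^2=2e,\qquad\partial_t|e|^2=-2\max_{\mathsf v\in C}\,e\cdot\mathsf v .
$$
Suppose that the compact set $\WF_K(u(\tau))$ does not meet $z_0+\tau C$. Then $|e(\tau,\cdot)|^2\geq4\eps$ on this set for some $\eps\in(0,\tau^2/3)$. Put $g=\eps(1+t)-|e|^2$. We have $g(0,z_0)=\eps$, and $g(\tau,\cdot)\leq-2\eps$ on $\WF_K(u(\tau))$. If $0\leq t\leq\tau$ and $g(t,z)\geq-\eps$, then $|z-z_0|\leq(C_0+1)\tau$. Hence $V_0(z)\subset C$, and
$$
\partial_tg+dg(\mathsf v)\geq\eps\qquad\text{for }\mathsf v\in V_0(z).
$$
A polynomial close to $g$ in $C^1$ on a large compact set contradicts the reversed form of Proposition~\ref{prop:escape}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:V0}]
Let $J\subset\bR$ be a finite set containing $0$, and let $(t_i)$ be a subdivision of $\bR$ containing $J$. Applying Lemma~\ref{lem:step} repeatedly, we obtain a $C_0$-Lipschitz polygon through $z_0$ whose vertex at time $t_i$ lies in $\WF_K(u(t_i))$. As the mesh tends to zero, a subsequence converges locally uniformly to a curve $\gamma$ with $\gamma(t)\in\WF_K(u(t))$ for $t\in J$.

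At a point of differentiability, $\dot\gamma(t)$ belongs for every $\eps>0$ to the closed convex hull of the sets $V_0(z)$ with $|z-\gamma(t)|\leq\eps$. Since $V_0$ has compact graph and convex values, $\dot\gamma(t)\in V_0(\gamma(t))$.

For the same reason, the solutions of this inclusion through $z_0$ form a compact set for locally uniform convergence. For each $t$, those with $\gamma(t)\in\WF_K(u(t))$ form a closed subset. We have shown that finitely many of these subsets always intersect, so they have a common point.
\end{proof}

\section{Singularities of the propagator}\label{sec:sharp}

We now prove Theorem~\ref{thm:sharp} and Corollary~\ref{cor:main}.

The first assertion of Theorem~\ref{thm:sharp} is a consequence of Theorem~\ref{thm:V0}. Suppose that no solution of $\dot\gamma\in V_0(\gamma)$ joins a point over $x$ to a point over $y$ in time $t$. By compactness, the same holds for neighbourhoods of $x$ and $y$. For cut-offs $\varphi,\psi$ supported there, $\psi U(t)\varphi$ maps distributions to smooth sections. By the closed graph theorem, its kernel is smooth.

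\subsection{Modes which are detected by the Casimir operators}

\begin{lemma}\label{lem:real}
Let $(\pi,w)$ be a mode at $x$ and $\kappa=\pi(K_x)$. There is a family $u$, bounded in $L^2$ and with supports shrinking to $x$, such that $\WF_K(u)$ contains a point $(\rho,\kappa)$ with $\rho$ over $x$.
\end{lemma}

\begin{proof}
Let $\delta_\eps$ be the dilations of $G_x$, and let $\eta\in C_c^\infty(G_x)$ be non-zero. The function $g\mapsto\eta(\delta_\eps g)\pi(g)w$, with values in $\cH_\pi\otimes E_x$, is a joint eigenfunction of the left-invariant operators $R_x$ and $K_{l,x}$ up to a relative error $O(\eps)$ in $L^2$. So is at least one of its non-zero coordinates $\phi_\eps\in C_c^\infty(G_x;E_x)$ in an orthonormal basis of $\cH_\pi$.

In the exponential coordinates of an adapted frame at $x$, dilated by $\delta_{1/h}$, the operator $h^dD$ converges to $D_x$ for $D\in\DO^{\leq d}$, with smooth convergence of the coefficients on compact sets (see \cite[Section 4]{FFF}). We transplant $\phi_{1/n}$ by these coordinates, with $h=h_n$ small enough, and normalise it. This gives unit vectors $u_{h_n}$ with supports shrinking to $x$ and
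$$
(P-1)u_{h_n}\to0,\qquad(h_n^{d_l}K_l-\kappa_l)u_{h_n}\to0 .
$$
Set $u_h=0$ for the other values of $h$. The sequence defines a unit vector of $\cK_1$, whose defect measure is carried by points $(\rho,\kappa)$ with $\rho$ over $x$. By Lemma~\ref{lem:measure} and Definition~\ref{def:WF}, the support of this measure lies in $\WF_K(u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}\,(1)]
Apply Theorem~\ref{thm:V0} to the family $u$ and the point $z_0=(\rho,\kappa)$ of Lemma~\ref{lem:real}. Let $x(t)$ be the projection of $\gamma(t)$ to $M$. By Proposition~\ref{prop:vel}, all vectors of $V_0(z_0)$ project to $v$. As $V_0$ has compact graph, $\dot x(0)=v$.

If $x(t)\notin S_t(x)$, there is a cut-off $\psi$, equal to $1$ near $x(t)$, such that $\psi U(t)u_h$ is bounded in $C^\infty$ for small $h$. By Proposition~\ref{prop:proj}\,(3), no point of $\WF_K(u(t))$ lies over $x(t)$. This is a contradiction.
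\end{proof}

\subsection{The flat case}

We use the standard properties of a positive Rockland operator on $G$, see \cite{HN,FR}. For non-trivial $\pi\in\widehat G$, the operator $\pi(R)$ is self-adjoint with compact resolvent, and the domains of its powers intersect in the smooth vectors. It controls every operator of order at most $m$, uniformly in $\pi$. In particular, $V_G$ is compact.

\begin{proof}[Proof of Theorem \ref{thm:sharp}\,(2)]
For small $t$, the curves of Theorem~\ref{thm:V0} issued from $x$ remain in the flat neighbourhood $\Omega$, where $\frac d{dt}p(x(t))\in V_G$. Thus $p(S_t(x))\subset tV_G$.

For the converse, we construct approximate solutions. Let $\cN=\ker(\pi(R)-1)\neq0$, and let $\Pi_\cN$ be the orthogonal projection on $\cN$. Let $(X_l)$ be a basis of $\fg_1$, viewed as left-invariant fields, and set
$$
A_l=\frac1m\,\partial_{\omega_l}\pi^\omega(R)\big|_{\omega=0},\qquad\tilde D=-i\sum_lA_lX_l,\qquad D=\Pi_\cN\tilde D .
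$$
For a smooth, compactly supported function $a$ on $\Omega$ with values in the smooth vectors,
$$
P\big(\pi(\delta_{1/h}g)a(g)\big)=\pi(\delta_{1/h}g)\big(\pi(R)a+hm\tilde Da+O(h^2)\big).
$$
Here and below, operators on $M$ act trivially on the factor $\cH_\pi$. For $a\in C_c^\infty(\Omega;\cN)$, put
$$
Ja=\pi(\delta_{1/h}g)\Big(a-hm\,(\pi(R)-1)^{-1}(1-\Pi_\cN)\tilde Da\Big).
$$
Then $(P-1)Ja=hmJDa+O(h^2)$ and $(P-1)^2Ja=O(h^2)$ in $L^2$. Since
$$
|\lambda^{1/m}-1-(\lambda-1)/m|\leq C(\lambda-1)^2\quad\text{for }\lambda\geq0,
$$
we get $(P^{1/m}-1)Ja=hJDa+O(h^2)$. Let $a(t)$ solve the symmetric hyperbolic system
\begin{equation}\label{eq:transport}
\partial_ta+\sum_l\Pi_\cN A_lX_la=0,
\end{equation}
with $a(0)\neq0$ supported near $x$. Its speeds lie in $V_G$. So, on a time interval independent of $\pi$, $a(t)$ is supported in a fixed compact subset of $\Omega$. Duhamel's formula gives
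$$
U(t)Ja(0)=e^{-it/h}Ja(t)+O(h).
$$
We have $\|Ja(t)\|\to\|a(0)\|$, whereas $\|R^{-1}Ja(0)\|\to0$. Hence $\psi U(t)\varphi$ is not smoothing when $\varphi=1$ on $\supp a(0)$ and $\psi=1$ on $\supp a(t)$. We now let $\supp a(0)$ shrink to $x$.

If $\dim\cN=1$, then $a(t,g)=a(0,g\,\Exp(-tv))$, and we obtain $\Exp(tv)\in S_t(x)$.

Suppose more generally that $\sum_l\omega_l\Pi_\cN A_l=c\,{\rm Id}$ on $\cN$, for some $\omega\in\fg_1^*$ and $c\in\bR$. Multiplication by a function of $\omega\circ p-tc$ then preserves the solutions of \eqref{eq:transport}. So $a(t)$ is supported near $\{\omega\circ p=tc\}$, and $S_t(x)$ meets this hypersurface.

Finally, let $(\pi,w)$ be any mode, with group velocity $v$, and let $\omega\in\fg_1^*$. By Rellich's theorem \cite{Kato}, the eigenvalues of $\pi^{\tau\omega}(R)$ near $1$ form analytic branches. One of them, written $\lambda(\tau)^m$, satisfies $\lambda(0)=1$ and $\lambda'(0)\geq\omega(v)$. For small $\tau\neq0$ its multiplicity is locally constant, so the compression of $\partial_\tau\pi^{\tau\omega}(R)$ to its eigenspace is scalar. The previous paragraph applies to a dilate of $\pi^{\tau\omega}$, with $c=\lambda'(\tau)$. Letting $\tau\to0$, we find $\max_{S_t(x)}\omega\circ p\geq t\,\omega(v)$. As $\omega$ and the mode are arbitrary, $tV_G\subset{\rm conv}\,p(S_t(x))$.
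\end{proof}

\subsection{Proof of Corollary \ref{cor:main}}

(1) We take $K$ empty. By the Rockland condition for characters, $r^{1/m}$ is a homogeneous function of $\xi|_{H^1}$, comparable to its norm. Outside $\Sigma_1$, the set $V$ reduces to the projection of the Hamiltonian field of $r^{1/m}$. Its flow preserves $r$ and changes $|\xi|$ at most exponentially, so it is complete on $S^*M\setminus\Sigma_1$. A ray is therefore either one of its orbits or contained in $\Sigma_1$. In the latter case, it is an abnormal extremal.

\smallskip

(2) Choose a local orthonormal frame $X_1,X_2$ of $H^1$, with $X_2$ spanning the characteristic line. Set $X_3=[X_1,X_2]$ and $X_4=[X_1,X_3]$. After symmetrisation, $X_4/i$ and $X_3^2-2X_2X_4$ are Casimir operators. Let $K$ consist of their cut-offs over a finite cover of $M$. The irreducible representations which are non-trivial on $X_4$ are given on $L^2(\bR)$ by
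$$
\pi(X_1)=\partial_y,\qquad\pi(X_2)=i(\beta y^2/2+\mu),\qquad\beta\neq0,\ \mu\in\bR .
$$
The two Casimir operators take the values $\beta$ and $2\beta\mu$, so they determine $\pi$. By \eqref{eq:directed}, the direction $\rho\in\Sigma_2$ is determined by the sign of $\beta$.

The eigenvalues $\lambda_n(\beta,\mu)$ of $\pi(R_x)$ are simple, and they depend smoothly on $(\beta,\mu)$ together with their eigenvectors. By homogeneity, the sets $Z_n=\{\lambda_n=1\}$ are disjoint submanifolds. Near a point of $Z_n$, the set $V$ is empty outside $Z_n$ and is a single vector, depending smoothly on the point, on $Z_n$. The group velocity is $(\partial_\mu\sqrt{\lambda_n})X_2$. The symbol $\{R,X_4/i\}$ is a combination of $X_1X_4$ and $X_2X_4$, which gives $|\dot\beta|\leq C|\beta|$. Since $\kappa$ is bounded on modes, a ray through a point of $Z_n$ stays in $Z_n$ and is unique. Such a ray exists by Lemma~\ref{lem:real} and Theorem~\ref{thm:V0}. This defines $\Phi_t$, and we conclude by applying Theorem~\ref{thm:main} to $u$ and to $U(t)u$. \qed

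\section{Regularity of transmitted waves}\label{sec:gain}

In this last section, we prove Theorem~\ref{thm:gain}. We fix a positive, invertible, elliptic and scalar $\Lambda\in\sL^1$, so that $\|u\|_{\sH^a}=\|\Lambda^au\|$. We first show that the evolution preserves the size of the classical frequencies.

\begin{lemma}\label{lem:Ha}
For every energy cut-off $\chi$, every $a\in\bZ$ and every $t$, the operator $\chi(P)U(t)$ is bounded on $\sH^a$ uniformly in $h$.
\end{lemma}

\begin{proof}
By duality, we may assume $a\geq1$. Conjugation by $\Lambda^a$ changes $\nabla_X$ by an element of $\sL^0$, and an endomorphism by an element of $\sL^{-1}$. Thus $\Lambda^aP\Lambda^{-a}=P+hT$ with $T\in h^{m-1}\cM^{m-1}$. For bounded non-real $\zeta$, put $A=(P-\zeta)^{-1}$ and $A_a=\Lambda^aA\Lambda^{-a}$. On smooth sections,
$$
A_a=\sum_{n<N}A(-hTA)^n+A_a(-hTA)^N .
$$
By \eqref{eq:scale}, the operator $TA$ gains one derivative in the norms $\|(1+P)^{b/m}\cdot\|$, $b\geq0$, at the cost of a factor $|{\rm Im}\,\zeta|^{-1}$. Since $\Lambda^a\in\cM^{sa}$, we also have
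$$
\|A_au\|\lesssim h^{-sa}|{\rm Im}\,\zeta|^{-1}\|P^{sa/m}u\| .
$$
Taking $N=sa+1$ gives $\|A_a-A\|\lesssim h|{\rm Im}\,\zeta|^{-N-1}$. By the Helffer--Sj\"ostrand formula, $\Lambda^aF\Lambda^{-a}=F+O(h)$, and similarly for $\chi(P)$. As $\chi(P)U(t)=\chi(P)e^{-itF/h}$, Gronwall's lemma concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gain}]
Let $u\in W^r$, and choose $\sigma>j$ with $a\sigma<r$. Take $\eta\in C_c^\infty(\bR)$ equal to $1$ on $[-1,1]$, and write
$$
\varphi u=y^\flat+y^\sharp,\qquad y^\flat=\eta(h^\sigma\Lambda)\varphi u .
$$
The operators $\eta(h^\sigma\Lambda)$ are bounded in H\"ormander's class of order $0$ and type $(1,0)$. In particular, they are uniformly pseudolocal, and uniformly bounded on $W^r$ by the proof of Lemma~\ref{lem:mixed}. By Proposition~\ref{prop:proj}\,(3), $\WF_0(y^\sharp)$ lies over $\supp\varphi$.

We claim that $\WF_0(U(\tau)y^\sharp)\subset\Sigma_j$ for all $\tau$. Put $y=\chi(P)U(\tau)y^\sharp$, and let $Q\in\sL^0$ be scalar and microsupported near a point outside $\Sigma_j$. Some section of $H^j$ is elliptic there, so $\Lambda^NQ\in\cM^{jN}$ and $\|Qy\|_{\sH^N}\lesssim h^{-jN}$. By Lemma~\ref{lem:Ha},
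$$
\|Qy\|_{\sH^{-N}}\lesssim\|y^\sharp\|_{\sH^{-N}}\lesssim h^{\sigma N}.
$$
Hence $\|Qy\|^2\lesssim h^{(\sigma-j)N}$ for every $N$, and Proposition~\ref{prop:proj}\,(2) proves the claim.

By Theorem~\ref{thm:V0} and Proposition~\ref{prop:vel}, every point of $\WF_0(U(t)y^\sharp)$ is joined to a point over $\supp\varphi$ by an abnormal extremal contained in $\Sigma_j$. No such point lies over $\supp\psi$. By Proposition~\ref{prop:proj}\,(1), there is an energy cut-off $\chi$ with
$$
\psi\chi(P)U(t)y^\sharp=O(h^\infty)\quad\text{in }C^\infty .
$$
For the other part, we have $\|\chi(P)U(t)y^\flat\|\lesssim h^r$, while Lemma~\ref{lem:Ha} gives $\|\chi(P)U(t)y^\flat\|_{\sH^N}\lesssim h^{-\sigma N}$. By interpolation,
$$
\|\chi(P)U(t)y^\flat\|_{\sH^a}\lesssim h^{r(1-a/N)-a\sigma},
$$
and the exponent is positive for large $N$. In view of \eqref{eq:LP}, $\psi U(t)\varphi u\in\sH^a$. The closed graph theorem gives the boundedness.
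\end{proof}

\begin{thebibliography}{99}

\bibitem{AMY} I. Androulidakis, O. Mohsen and R. Yuncken, \emph{A pseudodifferential calculus for maximally hypoelliptic operators and the Helffer--Nourrigat conjecture}, arXiv:2201.12060.

\bibitem{AC} J.-P. Aubin and A. Cellina, \emph{Differential inclusions}, Springer, 1984.

\bibitem{Ben} L. Benedetto, \emph{Quantum-classical correspondence and obstruction to dispersion on the Engel group}, arXiv:2408.16407.

\bibitem{CJT} Y. Chitour, F. Jean and E. Tr\'elat, \emph{Genericity results for singular curves}, J. Differential Geom. \textbf{73} (2006), 45--73.

\bibitem{CdVL} Y. Colin de Verdi\`ere and C. Letrouit, \emph{Propagation of well-prepared states along Martinet singular geodesics}, arXiv:2105.03305.

\bibitem{DH1} S. Dave and S. Haller, \emph{Graded hypoellipticity of BGG sequences}, arXiv:1705.01659.

\bibitem{DH2} S. Dave and S. Haller, \emph{The heat asymptotics on filtered manifolds}, arXiv:1712.07104.

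\bibitem{DS} M. Dimassi and J. Sj\"ostrand, \emph{Spectral asymptotics in the semi-classical limit}, Cambridge University Press, 1999.

\bibitem{DuH} J. J. Duistermaat and L. H\"ormander, \emph{Fourier integral operators II}, Acta Math. \textbf{128} (1972), 183--269.

\bibitem{FF} C. Fermanian-Kammerer and V. Fischer, \emph{Quantum evolution and sub-Laplacian operators on groups of Heisenberg type}, J. Spectr. Theory \textbf{11} (2021).

\bibitem{FFF} C. Fermanian-Kammerer, V. Fischer and S. Flynn, \emph{Quantization on filtered manifolds}, arXiv:2412.17448.

\bibitem{FR} V. Fischer and M. Ruzhansky, \emph{Quantization on nilpotent Lie groups}, Progress in Mathematics 314, Birkh\"auser, 2016.

\bibitem{HN} B. Helffer and J. Nourrigat, \emph{Hypoellipticit\'e maximale pour des op\'erateurs polyn\^omes de champs de vecteurs}, Progress in Mathematics 58, Birkh\"auser, 1985.

\bibitem{HSS} W. Hunziker, I. M. Sigal and A. Soffer, \emph{Minimal escape velocities}, Comm. Partial Differential Equations \textbf{24} (1999), 2279--2295.

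\bibitem{Iv} V. Ivrii, \emph{Wave fronts of solutions of symmetric pseudodifferential systems}, Siberian Math. J. \textbf{20} (1979).

\bibitem{Kato} T. Kato, \emph{Perturbation theory for linear operators}, Springer, 1966.

\bibitem{LL} B. Lascar and R. Lascar, \emph{Propagation des singularit\'es pour des \'equations hyperboliques \`a caract\'eristiques de multiplicit\'e au plus double et singularit\'es masloviennes II}, J. Analyse Math. \textbf{41} (1982).

\bibitem{Let} C. Letrouit, \emph{Propagation of singularities for subelliptic wave equations}, arXiv:2106.07216.

\bibitem{Mel84} R. B. Melrose, \emph{The wave equation for a hypoelliptic operator with symplectic characteristics of codimension two}, J. Analyse Math. \textbf{44} (1984/85), 134--182.

\bibitem{Mel86} R. B. Melrose, \emph{Propagation for the wave group of a positive subelliptic second-order differential operator}, in Hyperbolic equations and related topics (Katata/Kyoto, 1984), Academic Press, 1986, 181--192.

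\bibitem{Moh} O. Mohsen, \emph{Microlocal maximal hypoellipticity from the geometric viewpoint: I}, arXiv:2601.22122.

\bibitem{Mou} E. Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. \textbf{78} (1981), 391--408.

\bibitem{Sav} N. Savale, \emph{Spectrum and abnormals in sub-Riemannian geometry: the 4D quasi-contact case}, arXiv:1909.00409.

\bibitem{vEY} E. van Erp and R. Yuncken, \emph{A groupoid approach to pseudodifferential calculi}, J. Reine Angew. Math. \textbf{756} (2019), 151--182.

\end{thebibliography}

\end{document}
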